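\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newdefinition{rema}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\large{\bf Construction of grow-up and type II blow-up solutions for the semilinear heat equation below the Joseph--Lundgren exponent}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every exponent $p$ strictly between the Sobolev and the Joseph--Lundgren exponents, we construct positive radial solutions of $u_t=\Delta u+u^p$ in $\Rn$ which are global and unbounded. Every power of $t$ occurs as a grow-up rate. In the same range, we construct positive radial solutions in a ball, with smooth boundary values, whose blow-up in finite time is of type II and arbitrarily fast. All these solutions approach a singular steady state of infinite Morse index. The proofs integrate the equation in the radial variable, and a Carleman estimate takes the place of the usual finite dimensional reduction.
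\end{abstract}
\maketitle

\section{Introduction}
This paper deals with positive solutions of the semilinear heat equation
\begin{equation}\label{eq}
u_t=\Delta u+u^p,\qquad x\in\Rn,\quad n\ge3,
\end{equation}
in the range
\begin{equation}\label{range}
p_S=\frac{n+2}{n-2}<p<p_{JL}=\begin{cases}+\infty&\text{if }n\le10,\\ 1+\dfrac{4}{n-4-2\sqrt{n-1}}&\text{if }n\ge11.\end{cases}
\end{equation}
For $n\le 10$, this is the whole supercritical range.

Each nonnegative $u_0\in L^\infty(\Rn)$ generates a solution on a maximal interval $[0,T)$. If $T<+\infty$, the blow-up is of \emph{type I} when $(T-t)^{\frac1{p-1}}\|u(t)\|_{L^\infty}$ stays bounded, and of \emph{type II} otherwise. If $T=+\infty$ and $\|u(t)\|_{L^\infty}\to+\infty$, one speaks of \emph{grow-up}, or blow-up in infinite time.

When $p<p_S$, blow-up is of type I (Giga and Kohn \cite{GK}) and positive global solutions are bounded (Quittner \cite{Q21}). Solutions with a prescribed type I profile were built by Bricmont and Kupiainen \cite{BK} and by Merle and Zaag \cite{MZ}. Nguyen and Zaag \cite{NZ} showed that this behavior survives strong perturbations of the nonlinearity.

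For larger $p$, a solution may instead concentrate a steady state. When $p>p_{JL}$, this gives the type II solutions of Herrero and Vel\'azquez \cite{HV}. When $p\ge p_{JL}$, it gives the unbounded global solutions of Pol\'a\v{c}ik and Yanagida \cite{PY03,PY04}, whose rates were studied in \cite{FWY,FKWY,Mi06}. For grow-up at $p=p_S$, see Fila and King \cite{FK} and del Pino, Musso and Wei \cite{PMW20}.

In the range \eqref{range}, the known results mostly point the other way. Matano and Merle \cite{MM04} excluded radial type II blow-up for the homogeneous Dirichlet problem in a ball and, under an intersection hypothesis, in $\Rn$ (see also Mizoguchi \cite{Mi11}). Nonradial type II solutions are known for particular exponents, with concentration along a submanifold (see \cite{PMW21}, and also \cite{PMWZ}). Global solutions are known to be bounded under various assumptions on $u_0$ (Mizoguchi \cite{Mi05}, Matano and Merle \cite{MM11}, Quittner \cite{Q17}, Souplet \cite{So}; see the monograph \cite{QS}). To our knowledge, the existence of an unbounded global radial solution has remained open, for every $p$ in \eqref{range}, since the work \cite{PY03}.

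Let us introduce the steady states involved. Set
\begin{equation}\label{const}
m=\frac2{p-1},\quad L^{p-1}=m(n-2-m),\quad \gamma=\frac{n-2}2-m,\quad \omega^2=pL^{p-1}-\frac{(n-2)^2}4 .
\end{equation}
Condition \eqref{range} means that $\gamma>0$ and $\omega^2>0$. The function $U(x)=L|x|^{-m}$ is a singular steady state. The regular radial steady state $Q$ with $Q(0)=1$ is positive and decreasing, and $Q/U\to1$ at infinity (Joseph and Lundgren \cite{JL}; see also \cite{QS}). We write
$$Q_\lambda(x)=\lambda^{-m}Q(|x|/\lambda),\qquad\text{so that}\qquad \|Q_\lambda\|_{L^\infty}=\lambda^{-m}.$$
Since $\omega^2>0$, both $Q$ and $U$ have infinitely many unstable directions. We show that a solution can nevertheless follow the family $Q_\lambda$ with an almost arbitrary law.

\begin{theo}[\textbf{Existence of global solutions with a prescribed scale}]\label{th1}
Assume \eqref{range}. Let $\lambda_0\in\mathcal C^1([1,+\infty))$ be positive and satisfy, for some $C,\delta>0$,
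\begin{equation}\label{hyp}
t|\lambda_0'(t)|\le C\lambda_0(t),\qquad \lambda_0(t)\le Ct^{\frac12-\delta}.
\end{equation}
$i)$ For each $\varepsilon>0$, there is a positive, bounded and radial $u_0$, vanishing at infinity, such that the solution of \eqref{eq} with initial data $u_0$ is global and
\begin{equation}\label{main}
\limsup_{t\to+\infty}\ \sup_{x\in\Rn}\left|\frac{u(x,t)}{Q_{\lambda_0(t)}(x)}-1\right|\le\varepsilon .
\end{equation}
$ii)$ If $t\lambda_0'/\lambda_0$ has a limit as $t\to+\infty$, one can take $\varepsilon=0$.\\
$iii)$ In particular, for every $\alpha>0$, equation \eqref{eq} has a positive radial global solution with
$$\|u(t)\|_{L^\infty(\Rn)}\sim t^\alpha\quad\text{and}\quad u(x,t)\to U(x)\ \text{ for }x\ne0,\qquad\text{as }t\to+\infty .$$
\end{theo}

\begin{rema}
No monotonicity is required of $\lambda_0$. Thus there are also global solutions with $\liminf\|u(t)\|_{L^\infty}=0$ and $\limsup\|u(t)\|_{L^\infty}=+\infty$. The second condition in \eqref{hyp} keeps the scale below the self-similar scale $\sqrt t$.
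\end{rema}

\begin{rema}\label{remSturm}
The following picture is not used in the proofs, but it explains why intersection arguments do not rule these solutions out. The sign changes of $Q_\lambda-U$ form a nearly geometric sequence of radii, starting at $|x|\approx\lambda$. For $\lambda$ to tend to $0$, infinitely many sign changes must travel towards the origin. They cannot be created, by the Sturm property, but they can be stored in the tail of $u_0$.
\end{rema}

Sign changes can also be supplied through a boundary, and then the concentration may take place in finite time. We call a real function $\Theta$, defined on the left of $T$, \emph{admissible} if $\Theta(t)\to+\infty$ as $t\to T$ and if, for each $A>0$ and all $t_0$ close enough to $T$, it extends holomorphically to the disc $\{|t-t_0|<A/\Theta(t_0)\}$ with $|\Theta|\le2\Theta(t_0)$ there. For example, $(T-t)^{-\alpha}$ is admissible when $\alpha>1$.

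\begin{theo}[\textbf{Existence of type II blow-up solutions with a prescribed rate}]\label{th2}
Assume \eqref{range}. Let $\Theta$ be admissible and $\lambda=e^{-\Theta}$.\\
$i)$ For some $T_0<T$, equation \eqref{eq} has a smooth positive radial solution in $\{|x|<3\}\times[T_0,T)$ such that
$$u(0,t)=\lambda(t)^{-m},\qquad \sup_{|x|<3}\left|\frac{u(x,t)}{Q_{\lambda(t)}(x)}-1\right|\to0\quad\text{as }t\to T.$$
Moreover, $u-U$ and all its derivatives tend to $0$ as $t\to T$, locally uniformly in $\{0<|x|<3\}$. In particular, $u$ solves a Dirichlet problem in the unit ball with boundary values in $\mathcal C^\infty([T_0,T])$.\\
$ii)$ There is $c\in\mathcal C^\infty(\Rn\times[T_0,T])$, supported in $\{1\le|x|\le2\}$ and vanishing to infinite order at $t=T$, such that the equation $u_t=\Delta u+u^p+c(x,t)u$ has a positive radial solution in $\Rn\times[T_0,T)$, with bounded initial data, which coincides with the solution of $i)$ for $|x|\le1$.\\
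$iii)$ Given any increasing function $\Gamma$ on $(-\infty,T)$, there is an admissible $\Theta$ with $\Theta\ge\Gamma$ near $T$. Hence, the blow-up can be arbitrarily fast.
\end{theo}

\begin{rema}
Taking $T_0$ close to $T$ makes $c$ as small as we wish in any $\mathcal C^k$ norm. So the type I estimate of \cite{MM04} has no local version, and it is destroyed by arbitrarily weak smooth perturbations acting away from the singularity. This contrasts with the robustness of the type I profile found in \cite{NZ}. Theorem \ref{th2} does need time dependent boundary values or coefficients. We do not decide whether the unperturbed Cauchy problem has nonradial type II solutions for all $p$ in \eqref{range}. Theorem \ref{th1}, on the other hand, concerns the unperturbed Cauchy problem.
\end{rema}

The method of \cite{BK,MZ,NZ} controls finitely many unstable modes by a topological argument. It is not available here, and neither are the ordered steady states used in \cite{PY03}. Our proofs rest on three points.\\
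- We integrate outwards from $x=0$. In this direction, $U$ is \emph{stable}, because $\gamma>0$. This problem is ill posed, and we compensate with analyticity in time. The idea goes back to Tychonoff \cite{Ty} and is familiar in control theory \cite{LMR,LR}. It yields Theorem \ref{th2} directly.\\
- For Theorem \ref{th1}, we use it to build an approximate solution whose error decays like an arbitrary power of $t$. Using such an approximation to absorb the losses of a rough linear estimate is in the spirit of Krieger, Schlag and Tataru \cite{KST}. The selection of a rate by the tail of $u_0$ appears, for $p>p_{JL}$, in \cite{FWY,FKWY}.\\
- We invert the linearized operator by duality from a Carleman estimate in time, of the kind used for backward uniqueness \cite{LM,AN}. This selects the initial data along all the unstable directions at once. The time derivative of the potential is much too large for the classical argument, and Lemma \ref{spec} is what controls it.

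\section{Formulation of the problem}
Let $r=|x|$, $D=r\partial_r$ and $u=r^{-m}w$. Then $\Delta u+u^p-u_t=r^{-m-2}\mF(w)$, where
\begin{equation}\label{F}
\mF(w)=D^2w+2\gamma Dw+g(w)-r^2\partial_tw,\qquad g(w)=w^p-L^{p-1}w .
\end{equation}
We have $g(L)=0$ and $g'(L)=\gamma^2+\omega^2$. We put
$$G(v)=g(L+v)-g'(L)v .$$
This function is $\mathcal C^1$ on $[-L,+\infty)$, analytic near $0$, and vanishes to second order at $0$.

The regular steady states are $Q_\lambda=r^{-m}W(\xi)$, where
\begin{equation}\label{W}
\xi=\log\frac r\lambda,\qquad W(\xi)=e^{m\xi}Q(e^\xi),\qquad W''+2\gamma W'+g(W)=0 .
\end{equation}
As $\xi\to+\infty$, $W$ tends to $L$, which is a stable focus with exponents $-\gamma\pm i\omega$. Therefore
\begin{equation}\label{Wdec}
|W-L|+|W'|\le Ce^{-\gamma\xi}\ \ (\xi\ge0),\qquad |W'|\le CW,\qquad Q_\lambda\asymp(\lambda+r)^{-m}.
\end{equation}
Since $n\ge3$, a locally bounded function satisfying $u_t-\Delta u=F$ for $x\ne0$, with $F$ locally bounded, satisfies it across $x=0$ in the sense of distributions. Indeed, a cut-off at scale $\epsilon$ produces an error $O(\epsilon^{n-2})$. So it is enough to solve our equations for $r>0$.

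For Theorem \ref{th1}, we first regularize the scale. We use the forward similarity variables
$$y=\frac r{\sqrt t},\qquad s=\log t .$$
Let $\theta_0(s)=\frac s2-\log\lambda_0(e^s)$ for $s\ge0$, and $\theta_0(s)=\theta_0(0)$ for $s<0$. By \eqref{hyp}, $\theta_0$ is Lipschitz continuous. Let $\theta$ be its convolution with a centered Gaussian of mass one. Then $\theta$ is entire, each $\theta^{(k)}$ with $k\ge1$ is bounded on horizontal strips, and
\begin{equation}\label{theta}
\theta(s)\ge\delta\max(s,0)-C\qquad\text{for }s\in\R .
\end{equation}
Throughout Section \ref{sec3}, we take
\begin{equation}\label{lam}
\lambda(t)=e^{\ell(s)},\qquad \ell(s)=\frac s2-\theta(s),\qquad\text{so that}\qquad \xi=\log y+\theta(s).
\end{equation}
A narrow Gaussian makes $\sup|\theta-\theta_0|$ as small as we like. If $t\lambda_0'/\lambda_0$ has a limit, then $\theta-\theta_0\to0$ at $+\infty$, because the Gaussian is even. Furthermore, $|\lambda\partial_\lambda\log Q_\lambda|\le C$ by \eqref{Wdec}, and $\lambda(t+t_1)/\lambda(t)\to1$ for each fixed $t_1$. Parts $i)$ and $ii)$ of Theorem \ref{th1} therefore follow, after a translation in time, once we find a positive radial solution on $\Rn\times[t_1,+\infty)$, for some $t_1$, with $u/Q_\lambda$ bounded and
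\begin{equation}\label{goal}
\sup_{x\in\Rn}\left|\frac{u(x,t)}{Q_{\lambda(t)}(x)}-1\right|\to0\quad\text{as }t\to+\infty .
\end{equation}
Part $iii)$ is the case $\lambda_0=t^{-\alpha/m}$.

We look for $u=\varphi+q$, where $\varphi$ is an approximate solution. The equation for $q$ is
\begin{equation}\label{eqq}
\mP q:=q_t-\Delta q-p\varphi^{p-1}q=R+B(q),
\end{equation}
where
$$R=\Delta\varphi+\varphi^p-\varphi_t,\qquad B(q)=(\varphi+q)^p-\varphi^p-p\varphi^{p-1}q .$$
No initial condition is imposed on $q$.

\section{Proof of the existence of a global solution with the given scale}\label{sec3}
The proof of Theorem \ref{th1} has three parts.\\
- We construct $\varphi$ so that $R$ is as small as we need.\\
- We construct a right inverse of $\mP$ which loses only a fixed power of $t$.\\
- We solve \eqref{eqq} by a contraction argument.

We set $\kappa=\delta\min(\gamma/2,1)$ and $y_*=\min(y,1)$.

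\subsection{Construction of the approximate solution}
\begin{prop}[\textbf{Approximate solutions of every order}]\label{app}
For each $M>0$, there is a positive radial function $\varphi$, defined for $x\in\Rn$ and large $t$, such that
\begin{align}
|R|&\le C(t+r^2)^{-M},\label{estR}\\
\left|\frac{\varphi}{Q_{\lambda(t)}}-1\right|&\le Cy_*^2\left[\left(1+\frac r\lambda\right)^{-\gamma/2}+t^{-\kappa/2}\right].\label{estphi}
\end{align}
Here $C$ depends on $M$.
\end{prop}
Since $r/\lambda=ye^{\theta}$, the right-hand side of \eqref{estphi} is at most $Ct^{-\kappa/2}$, by \eqref{theta}.

We need two linear lemmas, one for the region $r\approx\lambda$ and one for the region $r\gtrsim\sqrt t$. Call a finite sum of terms $c\,\xi^le^{\mu\xi}$ with $\re\mu\le-\gamma$ an \emph{exponential polynomial}. Say that a function \emph{has an expansion} if, for each $K$, it equals an exponential polynomial up to $O(e^{-K\xi})$ as $\xi\to+\infty$. Let $\mE$ be the set of smooth real functions $\phi$ on $\R$ such that each $\phi^{(k)}$, $k\ge0$, has an expansion and is $O(e^{m\xi})$ as $\xi\to-\infty$.

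\begin{lemm}[\textbf{The inner linear problem}]\label{inner}
$i)$ $W-L$ has an expansion and $W'\in\mE$. If $l\ge1$ and $\phi_1,\dots,\phi_l\in\mE$, then $W^{p-l}\phi_1\cdots\phi_l\in\mE$.\\
$ii)$ For each integer $j\ge1$ and each $\phi\in\mE$, there is $X\in\mE$ such that
$$\left[(\partial_\xi+2j)^2+2\gamma(\partial_\xi+2j)+g'(W)\right]X=\phi .$$
\end{lemm}
\begin{proof} See \ref{apA}. \end{proof}

In the variables $(y,s)$, with $D=y\partial_y$, the linearization of $\mF$ at $L$ is
$$\mL=D^2+2\gamma D+\gamma^2+\omega^2-y^2\left(\partial_s-\tfrac12D\right).$$
For $\beta>0$ and $\nu\in\R$, let $\mO(\beta,\nu)$ be the set of functions $F(y,s)$, measurable in $y>0$, entire in $s$ and real for real $s$, with the following property: for every $b>0$ and every $a\in(0,\beta)$,
$$|F(y,s)|\le C_{a,b}\,y_*^\nu\left(e^{\re s}(1+y^2)\right)^{-a}\qquad\text{for }y>0,\ |\im s|\le b .$$
For real $s$, we have $e^s(1+y^2)=t+r^2$. These spaces decrease when $\beta$ or $\nu$ increases, and $\mO(\beta,\nu)\cdot\mO(\beta',\nu')\subset\mO(\beta+\beta',\nu+\nu')$.

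\begin{lemm}[\textbf{The outer linear problem}]\label{outer}
If $\nu>0$ and $F\in\mO(\beta,\nu)$, there is $\psi\in\mO(\beta,\nu)$ such that $\mL\psi=F$ in the sense of distributions for $y>0$.
\end{lemm}
\begin{proof} See \ref{apB}. \end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{app}}]
Fix an integer $K\ge\max(2,\gamma,2M/\kappa)$. Then fix an integer $J$ so large that the numbers $\nu_i=2J+1-K-(i-1)K^2$ satisfy
\begin{equation}\label{J}
\nu_K-K(K+1)\ge m+2 .
\end{equation}
Below, $c(s)$ stands for polynomials in $\ell',\ell'',\dots$. These are entire and bounded on horizontal strips.

\medskip\noindent\textbf{Step 1: Expansion in powers of $y^2$.} Let $W_0=W$. For a function $W_j(\xi,s)$, we have
\begin{align*}
D(y^{2j}W_j)&=y^{2j}(\partial_\xi+2j)W_j,\\
r^2\partial_t(y^{2j}W_j)&=y^{2j+2}(\partial_s-j-\ell'\partial_\xi)W_j .
\end{align*}
Hence the coefficient of $y^{2j}$, $j\ge1$, in the formal series $\mF(\sum_j y^{2j}W_j)$ vanishes when
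\begin{multline}\label{rec}
\left[(\partial_\xi+2j)^2+2\gamma(\partial_\xi+2j)+g'(W)\right]W_j=(\partial_s-j+1-\ell'\partial_\xi)W_{j-1}\\
-\sum_{l=2}^j\binom plW^{p-l}\sum_{\substack{j_1+\dots+j_l=j\\ j_i\ge1}}W_{j_1}\cdots W_{j_l}.
\end{multline}
For $j=1$, the right-hand side is $-\ell'W'$. By Lemma \ref{inner} and induction, we can solve \eqref{rec} for $1\le j\le J$, each $W_j$ being a finite sum of terms $c(s)\phi(\xi)$ with $\phi\in\mE$. The function $\Xi=\sum_{j=1}^Jy^{2j}W_j$ then satisfies
\begin{equation}\label{Xi}
|\Xi|\le Cy^2\min(1,e^{-\gamma\xi/2})\,W\qquad\text{for }y\le2 .
\end{equation}
In particular, $|\Xi|\le W/2$ there when $t$ is large. Let $\chi$ be a smooth cut-off with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty)$. We define
$$v=\chi(y)\,(W-L+\Xi),\qquad E=\mF(L+v).$$
Both functions vanish for $y\ge2$, and $v$ is bounded.

\medskip\noindent\textbf{Step 2: Replacing $v$ and $E$ by entire functions of $s$.} We claim that, for $y\le2$ and large $t$,
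\begin{equation}\label{Eform}
E=\sum e(y)c(s)\phi(\xi)+O(y^{2J+2}e^{-K\xi}),\qquad |e(y)|\le Cy^{2J+2},
\end{equation}
where the sum is finite and each $\phi$ is bounded and has an expansion.

For $y\le1$, expand $(W+\Xi)^p$ by the binomial formula up to an order $l_0\ge\max(J,2K/\gamma)$. By \eqref{Xi}, the remainder is $O(y^{2J+2}e^{-K\xi})$. The other terms of $E$ form a polynomial in $y^2$, whose coefficients of degree at most $J$ vanish by \eqref{W} and \eqref{rec}. The remaining coefficients have the required form by Lemma \ref{inner}. For $1<y\le2$, write $E=\mL v+G(v)$ and expand $G$ at $0$, using $|v|\le Ce^{-\gamma\xi/2}$. This proves \eqref{Eform}.

The function $v$ is also a finite sum of terms $e(y)c(s)\phi(\xi)$, with $e$ bounded. In both sums, we replace each $\phi$ by the real exponential polynomial $\bar\phi$ made of the terms of its expansion with $\re\mu\ge-K$. This defines $\bar v$ and $\bar E$, which we extend by $0$ for $y>2$. For all real $\xi$,
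$$|\phi-\bar\phi|\le C\left(e^{-K\xi}+e^{-(K+1)\xi}\right).$$
For bounded $\im\xi$,
$$|\bar\phi|\le C\left(e^{-\gamma\re\xi/2}+e^{-(K+1)\re\xi}\right).$$
Recall that $\xi=\log y+\theta(s)$, and that $\theta(s)-\theta(\re s)$ is bounded on horizontal strips. Using \eqref{theta}, we obtain
\begin{equation}\label{bar1}
\bar v\in\mO(\kappa,-K-1),\qquad \bar E\in\mO(\kappa,\nu_1),
\end{equation}
and, for large $t$,
\begin{equation}\label{bar2}
|v-\bar v|\le Cy^{-K-1}t^{-\delta K}\mathbf 1_{y\le2},\qquad |E-\bar E|\le Cy^{\nu_1}t^{-\delta K}\mathbf 1_{y\le2}.
\end{equation}

\medskip\noindent\textbf{Step 3: The outer correction.} Let $G_K$ be the Taylor polynomial of degree $K$ of $G$ at $0$. Write $G_K(v+\psi)-G_K(v)=\psi\,\Pi(v,\psi)$, where $\Pi$ is a polynomial of degree at most $K-1$ with no constant term. Starting from $\psi_0=0$, we use Lemma \ref{outer} to solve
$$\mL\psi_{i+1}=-\bar E-\psi_i\,\Pi(\bar v,\psi_i),\qquad 0\le i<K,$$
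applying it at each step to the increment $\psi_{i+1}-\psi_i$.

By induction,
$$\psi_i\in\mO(\kappa,\nu_i),\qquad \psi_i-\psi_{i-1}\in\mO(i\kappa,\nu_i).$$
Indeed, $\psi_i\Pi(\bar v,\psi_i)-\psi_{i-1}\Pi(\bar v,\psi_{i-1})$ is the product of $\psi_i-\psi_{i-1}$ by a polynomial in $(\bar v,\psi_i,\psi_{i-1})$ of degree at most $K-1$ with no constant term. By \eqref{bar1}, this polynomial belongs to $\mO(\kappa,-K^2)$.

We now set $\psi=\psi_K$ and $\varphi=r^{-m}(L+v+\psi)$. Since $W\ge cy_*^m$, we have $|\psi|\le Cy_*^2t^{-\kappa/2}W$ by \eqref{J}. Together with \eqref{Xi} and \eqref{Wdec}, this gives \eqref{estphi}. In particular, $\varphi>0$ for large $t$. Finally,
\begin{align*}
\mF(L+v+\psi)&=(E-\bar E)+\left[\mL\psi+\bar E+\psi\Pi(\bar v,\psi)\right]+\psi\left[\Pi(v,\psi)-\Pi(\bar v,\psi)\right]\\
&\quad+\left[(G-G_K)(v+\psi)-(G-G_K)(v)\right].
\end{align*}
The first and third terms are controlled by \eqref{bar2}. The second belongs to $\mO((K+1)\kappa,\nu_{K+1})$. The fourth is at most $C|\psi|(|v|+|\psi|)^K$, because $|G'(z)-G_K'(z)|\le C|z|^K$ on bounded subsets of $[-L,+\infty)$. Hence, by \eqref{bar1}, \eqref{bar2} and \eqref{J}, each term is bounded by
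$$Cy_*^{\nu_K-K(K+1)}(t+r^2)^{-K\kappa/2}\le Cy_*^{m+2}(t+r^2)^{-M}.$$
Since $y_*\le r$ for $t\ge1$, this proves \eqref{estR}.
\end{proof}

\subsection{A right inverse for the linearized operator}
The main point is the following property of $H=-\Delta-pQ^{p-1}$. It says that an approximate eigenfunction with small positive energy carries little mass near the origin. Here $\|\cdot\|$ is the norm of $L^2(\Rn)$ and $\varpi(r)=(1+r)^{-2-\gamma}$.

\begin{lemm}[\textbf{Low energy estimate}]\label{spec}
For each $\eta>0$, there exist $C_\eta>0$ and $k_\eta\in(0,1)$ such that, for $0<k\le k_\eta$ and all radial $Z\in\mathcal C_c^\infty(\Rn)$,
$$\int\varpi Z^2dx\le\eta k^2\|Z\|^2+C_\eta k^{-2}\|(H-k^2)Z\|^2 .$$
\end{lemm}
\begin{proof}
Let $F=(H-k^2)Z$, and write $Z=r^{-\frac{n-2}2}z$ and $F=r^{-\frac{n-2}2}f$. Up to a fixed factor, $\|Z\|^2=\int z^2r\,dr$ and $\|F\|^2=\int f^2r\,dr$. By \eqref{const},
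\begin{equation}\label{odez}
D^2z+\left(\omega^2+b(r)+k^2r^2\right)z=-r^2f,
\end{equation}
where $b=pr^2Q^{p-1}-pL^{p-1}$ is $O(r^{-\gamma})$ for $r\ge1$. Let $A=(|z|+|Dz|)(1/k)$.

\emph{The region $r\ge1/k$.} In the variable $\rho=kr\ge1$, the function $\tilde z=\rho^{1/2}z$ satisfies
$$\tilde z''+\left(1+O(\rho^{-2})\right)\tilde z=\tilde f:=-k^{-2}\rho^{1/2}f,$$
and
$$\int\tilde z^2d\rho\le Ck^2\|Z\|^2,\qquad \int\tilde f^2d\rho\le Ck^{-2}\|F\|^2 .$$
By the equation and interpolation, $\int_1^\infty\tilde z'^2d\rho\le Ck^2\|Z\|^2+Ck^{-2}\|F\|^2$. The perturbation $O(\rho^{-2})$ is integrable. So Gronwall's lemma gives, for $X\ge2$ and $1\le\rho\le X$,
$$A\le C\left(|\tilde z(\rho)|+|\tilde z'(\rho)|\right)+C\int_1^X|\tilde f|,$$
with $C$ independent of $X$ and $k$. We square this inequality and average it over $\rho\in[1,X]$:
\begin{equation}\label{A}
A^2\le\frac CXk^2\|Z\|^2+CXk^{-2}\|F\|^2 .
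\end{equation}
Also, $\int_{r\ge1/k}\varpi Z^2\le k^{2+\gamma}\|Z\|^2$.

\emph{The region $1\le r\le1/k$.} The solutions of $D^2z+\omega^2z=0$ are bounded, and $\int_1^{1/k}(|b|+k^2r^2)\frac{dr}r\le C$. By \eqref{odez} and Gronwall's lemma,
$$|z|+|Dz|\le CA+C\int_1^{1/k}|f|\,r\,dr\le C\left(A+k^{-1}\|F\|\right).$$
Since $\int_1^\infty\varpi\,r\,dr<+\infty$, this region contributes at most $C(A^2+k^{-2}\|F\|^2)$.

\emph{The region $r\le1$.} Uniformly in $k\in[0,1]$,
$$\|Z\|_{L^2(B_1)}\le C\left(|Z(1)|+|Z'(1)|+\|F\|\right).$$
Otherwise, the $H^2$ estimate in $B_1$ and compactness would give, for some $k\in[0,1]$, a nonzero radial solution of $(H-k^2)Z=0$ with zero Cauchy data at $r=1$. Hence this region also contributes at most $C(A^2+k^{-2}\|F\|^2)$.

The lemma follows from \eqref{A}, by taking $X$ large and $k_\eta$ small.
\end{proof}

For $N>0$, we set $\|F\|_N=\sup t^{N+2}(1+r)^{\frac{n+1}2}|F(x,t)|$.

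\begin{prop}[\textbf{Solvability of the linearized equation}]\label{lin}
There exist $N_0$ and $N_1$, depending only on $n$, $p$ and the function $\lambda$, with the following property. Let $N\ge N_0$, and let $\varphi$ be radial and satisfy \eqref{estphi} with some constant. Then there exist $t_0$, $C$ and a linear map $\mS$ such that, for each radial $F$ on $\Rn\times(t_0,+\infty)$ with $\|F\|_N<+\infty$, the function $q=\mS F$ is radial, solves $\mP q=F$, and satisfies
\begin{equation}\label{estq}
|q(x,t)|\le C\|F\|_N\,t^{-N+N_1}(1+r)^{-\frac{n-1}2}\qquad\text{for }t\ge t_0+2 .
\end{equation}
\end{prop}
\begin{proof}
\textbf{Step 1: Bounds on the potential.} Let
$$V_0=pQ_\lambda^{p-1},\qquad V_1=p\varphi^{p-1}-V_0,\qquad \varpi_\lambda=\lambda^{-2}\varpi(r/\lambda).$$
Since $V_0=pr^{-2}W(\xi)^{p-1}$ and $\ell'$ is bounded, \eqref{Wdec} gives $|\partial_tV_0|\le C_0t^{-1}\varpi_\lambda$. The constant $C_0$ does not depend on $\varphi$ or $N$. Next, $V_0\le Cr^{-2}$ and \eqref{estphi} give
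$$|V_1|\le\frac Ct\left[(1+r/\lambda)^{-\gamma/2}+t^{-\kappa/2}\right].$$
So there is $\rho_0$ such that $2V_1^2\le t^{-2}$ for $r\ge\rho_0\lambda$ and $t$ large. For $r\le\rho_0\lambda$, we have $2V_1^2\le Ct^{-2}\le C'(\lambda^2/t)\,t^{-1}\varpi_\lambda$, and $\lambda^2/t\to0$. Thus, for large $t$,
\begin{equation}\label{pot}
|\partial_tV_0|+2V_1^2\le t^{-2}+(C_0+1)t^{-1}\varpi_\lambda .
\end{equation}

Let $S(t)=-\Delta-V_0-N/t$. We rescale Lemma \ref{spec} by $\lambda$, with $k^2=N\lambda^2/t$, which tends to $0$. For large $t$ and radial $Z\in\mathcal C_c^\infty$, we obtain
$$\frac1t\int\varpi_\lambda Z^2\le\frac{\eta N}{t^2}\|Z\|^2+\frac{C_\eta}N\|SZ\|^2 .$$
Choose $\eta=\frac1{2(C_0+1)}$ and $N_0=\max(4,(C_0+1)C_\eta)$. Then, if $N\ge N_0$ and $t_0$ is large, \eqref{pot} yields
\begin{equation}\label{abs}
\int\left(|\partial_tV_0|+2V_1^2\right)Z^2\le\frac{N-1}{t^2}\|Z\|^2+\|SZ\|^2\qquad\text{for }t\ge t_0 .
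\end{equation}

\medskip\noindent\textbf{Step 2: The Carleman estimate.} Let $\zeta\in\mathcal C_c^\infty(\Rn\times(t_0,+\infty))$ be radial, and let $Z=t^{-N}\zeta$. The formal adjoint of $\mP$ satisfies
$$t^{-N}\mP^*\zeta=-Z_t+SZ-V_1Z .$$
Since $S$ is symmetric and $\partial_tS=Nt^{-2}-\partial_tV_0$, an integration by parts in $t$ gives
$$\int\|-Z_t+SZ\|^2dt=\int\left(\|Z_t\|^2+\|SZ\|^2+\frac N{t^2}\|Z\|^2\right)dt-\iint\partial_tV_0\,Z^2 .$$
The left-hand side is at most $2\iint(t^{-N}\mP^*\zeta)^2+2\iint V_1^2Z^2$. Using \eqref{abs}, we conclude that
\begin{equation}\label{carl}
\iint(t^{-N-1}\zeta)^2\le2\iint(t^{-N}\mP^*\zeta)^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: Duality and pointwise bounds.} By \eqref{carl}, the linear form $t^{-N}\mP^*\zeta\mapsto\iint F\zeta$ is well defined, with norm at most $\sqrt2\,\|t^{N+1}F\|_{L^2}\le C\|F\|_N$. Let $t^Nq$ be the element that represents it in the $L^2$ closure of its domain. Then $q$ is radial, depends linearly on $F$, and $\|t^Nq\|_{L^2}\le C\|F\|_N$. The identity $\iint q\,\mP^*\zeta=\iint F\zeta$ holds for radial $\zeta$, hence for all $\zeta$ by averaging over rotations. So $\mP q=F$.

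Because $q$ is radial, we have for $t\ge t_0+2$
$$\|q\|_{L^2(B_1(x)\times(t-1,t))}\le C\|F\|_N\,t^{-N}(1+|x|)^{-\frac{n-1}2}.$$
As $\ell'$ is bounded, $\lambda\ge t^{-C_1}$ for large $t$, with $C_1>0$ depending only on $\lambda$. Thus $p\varphi^{p-1}\le Ct^{2C_1}$. The local $L^2$--$L^\infty$ estimate for parabolic equations, on a cylinder of radius $t^{-C_1}$, gives
$$|q(x,t)|\le Ct^{\frac{(n+2)C_1}2}\|q\|_{L^2(B_1(x)\times(t-1,t))}+C\sup_{B_1(x)\times(t-1,t)}|F| .$$
This is \eqref{estq} with $N_1=(n+2)C_1/2$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th1}}
For large $t$, we have $t^{-C_1}\le\lambda\le t$, and any $\varphi$ as in Proposition \ref{app} satisfies $\varphi\asymp(\lambda+r)^{-m}$. Hence there is $N_2$, depending only on $p$ and $C_1$, such that
$$\varphi^{-1}\le Ct^{N_2}(1+r)^m,\qquad \varphi^{p-2}\le Ct^{N_2}(1+r)^{m-2}.$$
We fix $N\ge\max(N_0,2N_1+N_2+3)$. We then take $\varphi$ from Proposition \ref{app} with $M=N+3+\frac{n+1}4$, and $t_0$, $\mS$ from Proposition \ref{lin}. For $t_1\ge t_0+2$, consider the map
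$$\Psi(F)=\mathbf 1_{t>t_1}\left(R+B(\mS F)\right)$$
on the set of radial functions with $\|F\|_N\le1$.

Since $m<\frac{n-1}2$, estimate \eqref{estq} gives $|\mS F|\le Ct^{-1}\varphi\le\varphi/2$ for $t>t_1$, if $t_1$ is large. For $|q|,|\tilde q|\le\varphi/2$, we have
$$|B(q)-B(\tilde q)|\le C\varphi^{p-2}(|q|+|\tilde q|)\,|q-\tilde q| .$$
It follows that
$$|B(\mS F)-B(\mS\tilde F)|\le Ct^{-2N+2N_1+N_2}(1+r)^{m-n-1}\|F-\tilde F\|_N .$$
By the choice of $N$ and $M$, and by \eqref{estR},
$$\|\Psi(0)\|_N\le\frac C{t_1},\qquad \|\Psi(F)-\Psi(\tilde F)\|_N\le\frac C{t_1}\|F-\tilde F\|_N,$$
where $C$ does not depend on $t_1$. So $\Psi$ has a fixed point $F$ when $t_1$ is large.

The function $u=\varphi+\mS F$ is positive and radial, and solves \eqref{eq} for $t>t_1$ in the sense of distributions. By \eqref{estphi},
$$\left|\frac u{Q_\lambda}-1\right|\le C\left(t^{-\kappa/2}+t^{-1}\right).$$
In particular, $u$ is bounded on bounded time intervals and vanishes at spatial infinity. It is therefore smooth, and it is the solution of the Cauchy problem with data $u(t_1+1)$. This proves \eqref{goal}, and Theorem \ref{th1} follows. \qed

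\section{Proof of the existence of a type II blow-up solution with the given rate}
In this section, $\lambda=e^{-\Theta(t)}$ and $\xi=\log r+\Theta(t)$. We fix $t_0$ close to $T$ and set
$$\Theta_0=\Theta(t_0),\qquad d=\frac A{\Theta_0},\qquad I=(t_0-d,t_0+d),\qquad r_0=e^{-3\Theta_0/4},$$
where $A$ is chosen below. We solve $\mF(w)=0$ for $t\in I$, first for $r\le r_0$ and then for $r_0\le r\le3$. We then patch the solutions obtained for different values of $t_0$.

\subsection{The region $r\le r_0$}
For small $\eta\in(0,1)$, $W$ extends holomorphically and without zeros to
$$\Sigma=\left\{\xi\in\mathbb C:\ |\im\xi|<\eta\left(1+\max(\re\xi,0)\right)\right\},$$
and
\begin{equation}\label{Wc}
|W-L|+|W'|\le Ce^{-\gamma\re\xi/2}\qquad\text{for }\xi\in\Sigma,\ \re\xi\ge0 .
\end{equation}
Indeed, $Q$ is analytic on $[0,+\infty)$, which handles each part of $\Sigma$ where $\re\xi$ is bounded from above. Moreover, for small $|\phi|$, the exponents $e^{i\phi}(-\gamma\pm i\omega)$ have real part less than $-3\gamma/4$. So $L$ remains exponentially stable for \eqref{W} along the rays $\xi_1+e^{i\phi}\R_+$, with $\xi_1$ large, and this handles the rest of $\Sigma$.

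We look for $w=W(\xi)(1+\psi(\xi,t))$. The equation $\mF(w)=0$ becomes
\begin{multline}\label{eqpsi}
\psi_{\xi\xi}+2\Big(\gamma+\frac{W'}W\Big)\psi_\xi+(p-1)W^{p-1}\psi\\
=e^{2\xi-2\Theta}\Big[\psi_t+\Theta'\Big(\psi_\xi+(1+\psi)\frac{W'}W\Big)\Big]-W^{p-1}\left[(1+\psi)^p-1-p\psi\right].
\end{multline}
The set $\Sigma$ is the union of the paths $x\mapsto x+ih(1+\max(x,0))$, $|h|<\eta$. Along them, the operator on the left converges exponentially to $\partial_\xi^2+(n-2)\partial_\xi$ at $-\infty$, and to $\partial_\xi^2+2\gamma\partial_\xi+\gamma^2+\omega^2$ at $+\infty$. Hence its propagator is uniformly bounded in the direction of increasing $x$. For a holomorphic right-hand side $f$ which is $O(e^{\re\xi})$, Duhamel's formula from $-\infty$ thus gives a holomorphic solution $\mT f$ with
\begin{equation}\label{duh}
|\mT f|+|\partial_\xi\mT f|\le C\int_{-\infty}^{\re\xi}|f|\,dx,
\end{equation}
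the integral being taken along the path through $\xi$.

We use the admissibility of $\Theta$ with a constant much larger than $A$, and the Schwarz lemma. For $t_0$ close to $T$, this gives
\begin{equation}\label{sch}
|\Theta(t)-\Theta_0|\le\frac{\eta}{20}\Theta_0\qquad\text{for complex }t\text{ with }|t-t_0|\le6d .
\end{equation}
By Cauchy's inequalities, the Taylor coefficients $c_i$ at $t_0$ of each of the functions $e^{-2\Theta}$ and $\Theta'e^{-2\Theta}$ then satisfy
\begin{equation}\label{ci}
\sum_i|c_i|(3d)^i\le e^{-3\Theta_0/2}.
\end{equation}

Let $\Sigma_0=\Sigma\cap\{\re\xi<\Theta_0/2\}$ and $\varrho=e^{\re\xi-\Theta_0/2}\in(0,1)$, so that $|e^{2\xi}|=\varrho^2e^{\Theta_0}$. For a series $\psi=\sum_j\psi_j(\xi)(t-t_0)^j$ with coefficients holomorphic in $\Sigma_0$, define
$$\|\psi\|_{\rm in}=\sum_{j\ge0}\ \sup_{\Sigma_0}\ \varrho^{-1}d^j(3-\varrho)^j\left(|\psi_j|+|\psi_j'|\right).$$
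We apply $\mT$ to the right-hand side of \eqref{eqpsi}, one coefficient at a time. In \eqref{duh}, $dx=d\varrho/\varrho$, and $(3-\varrho)^{-j}$ increases with $\varrho$. Using \eqref{ci}, we find the following bounds in the norm $\|\cdot\|_{\rm in}$.\\
- The term independent of $\psi$ contributes at most $Ce^{-\Theta_0/2}$.\\
- The linear terms containing $\Theta'$ give an operator of norm at most $Ce^{-\Theta_0/2}$.\\
- The term containing $\psi_t$ gives an operator of norm at most $Cd^{-1}e^{-\Theta_0/2}$, because
$$(j+1)(3-\varrho)^j\int_0^\varrho(3-\varrho')^{-j-1}d\varrho'\le2\qquad\text{for all }j\ge0 .$$
- The last term is a convergent power series in $\psi$ starting at order two, and $\|\mT(W^{p-1}\psi^{(1)}\cdots\psi^{(l)})\|_{\rm in}\le C\prod_i\|\psi^{(i)}\|_{\rm in}$, with $C$ independent of $l$.

For $t_0$ close to $T$, the contraction principle therefore gives a solution of \eqref{eqpsi} with $\|\psi\|_{\rm in}\le Ce^{-\Theta_0/2}$. It is holomorphic in $\Sigma_0\times\{|t-t_0|<2d\}$, real for real arguments, and it satisfies
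\begin{equation}\label{estpsi}
|\psi|+|\psi_\xi|\le C\varrho\,e^{-\Theta_0/2}.
\end{equation}
By \eqref{sch}, this defines $w$ for $0<r\le r_0$ and $t\in I$.

When $r=r_0$ and $t$ is complex with $|t-t_0|<2d$, \eqref{sch} shows that $\xi=\Theta(t)-3\Theta_0/4$ belongs to $\Sigma_0$ and that $\re\xi\ge\Theta_0/5$. Let $c_*=\min(\gamma/10,1/2)$, which does not depend on $A$. From \eqref{Wc}, \eqref{estpsi} and Cauchy's inequalities, we deduce that
\begin{equation}\label{data}
|\partial_t^j(w-L)(r_0,t)|+|\partial_t^jDw(r_0,t)|\le Cj!\,d^{-j}e^{-c_*\Theta_0}\qquad\text{for }t\in I,\ j\ge0 .
\end{equation}

\subsection{The region $r_0\le r\le3$}
Here we solve for $v=w-L$ the integral equation
\begin{equation}\label{volt}
v(r,t)=v_0(r,t)+\int_{r_0}^r\mathcal G\Big(\log\frac r{\rho}\Big)\left[\rho^2v_t-G(v)\right](\rho,t)\,\frac{d\rho}{\rho}.
\end{equation}
In this formula, $\mathcal G(x)=\omega^{-1}e^{-\gamma x}\sin\omega x$, and $v_0$ solves $(D^2+2\gamma D+\gamma^2+\omega^2)v_0=0$ with the Cauchy data $(w-L,Dw)(r_0,t)$ found above. We use the Gevrey norm
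$$\|v\|_{\rm out}=\sum_{j\ge0}\ \sup_{[r_0,3]\times I}\beta_j(r)|\partial_t^jv|,\qquad \beta_j(r)=\frac{(12-2r)^{2j}}{(2j)!}.$$
It is an algebra norm, since $\binom ji\le\binom{2j}{2i}$. By \eqref{data} and the inequality $(j!)^2\le(2j)!$,
$$\|v_0\|_{\rm out}\le Ce^{-c_*\Theta_0+144/d}=Ce^{-c_*\Theta_0/2},$$
where we now fix $A=288/c_*$.

Since $\mathcal G\in L^1(\R_+)$ and each $\beta_j$ is nonincreasing, the term containing $G(v)$ is quadratic and has a small Lipschitz constant on small balls. For the term containing $v_t$, we use $\rho\,|\mathcal G(\log\frac r\rho)|\le\rho\log\frac r\rho\le r-\rho$. For $j\ge1$,
$$\beta_j(r)\int_{-\infty}^r\frac{r-\rho}{\beta_{j+1}(\rho)}\,d\rho=\frac{j+1}{4j}\le\frac12 .$$
For $j=0$, the integral over $[0,r]$ is at most $\frac14$. So this term defines a linear operator of norm at most $\frac12$.

Therefore, for $t_0$ close to $T$, equation \eqref{volt} has a solution with
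\begin{equation}\label{estv}
\|v\|_{\rm out}\le Ce^{-c_*\Theta_0/2}.
\end{equation}

\subsection{Conclusion of the proof of Theorem \ref{th2}}
\begin{proof}[\textbf{Proof of $i)$}]
The function $w$ is $\mathcal C^1$ across $r=r_0$. Hence $u=r^{-m}w$ is a positive and bounded distributional solution of \eqref{eq} in $\{|x|<3\}\times I$, and so it is smooth. By \eqref{estpsi}, $u(0,t)=\lambda(t)^{-m}$. By \eqref{estpsi}, \eqref{estv} and \eqref{Wdec},
$$\left|\frac u{Q_\lambda}-1\right|\le Ce^{-c_*\Theta_0/2}.$$

The solutions attached to two values of $t_0$ agree on their common time interval. Indeed, if $\sum_ka_k(t)r^{2k}$ is the Taylor series of $u$ at $r=0$, equation \eqref{eq} expresses $2(k+1)(2k+n)a_{k+1}$ in terms of $a_k'$ and $a_0,\dots,a_k$. So the series is determined by $a_0=\lambda^{-m}$. Moreover, smooth positive solutions of \eqref{eq} are real analytic in $x$ (Friedman \cite{Fr}).

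We thus obtain a single solution on some interval $[T_0,T)$. By \eqref{estv}, each $\partial_t^jv$ tends to $0$ as $t\to T$, uniformly for $r$ in compact subsets of $(0,3)$. The derivatives in $r$ are then handled by the equation $\mF(L+v)=0$.
\end{proof}

\begin{proof}[\textbf{Proof of $ii)$}]
With the cut-off $\chi$ of Section \ref{sec3}, set
$$\hat u=\chi(r)u+(1-\chi(r))U,\qquad c=\frac{\hat u_t-\Delta\hat u-\hat u^p}{\hat u}.$$
Since $u$ and $U$ are positive solutions, $c$ is supported in $\{1\le r\le2\}$. By $i)$, $c$ and all its derivatives tend to $0$ as $t\to T$.
\end{proof}

\begin{proof}[\textbf{Proof of $iii)$}]
For a summable sequence $b_k>0$, let $\Upsilon(z)=\sum_{k\ge4}b_kz^{-1/k}$. This function decreases to $0$ on $[1,+\infty)$, and we define $\Theta$ by $\Upsilon(\Theta(t))=T-t$.

Let $z_0$ be large. In the disc $\{|z-z_0|<z_0/2\}$, we have $\re\Upsilon'<0$, so $\Upsilon$ is injective there. By Koebe's theorem, the image contains the disc of center $\Upsilon(z_0)$ and radius $z_0|\Upsilon'(z_0)|/8\ge b_4z_0^{-1/4}/32$. This radius is much larger than $1/z_0$, so $\Theta$ is admissible.

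If $e^{k-1}\le\Theta(t)\le e^k$, then $T-t\ge\tau_k:=e^{-1}\sum_{j\ge k}b_j$. It remains to choose the $b_j$ so that $\tau_k$ tends to $0$ slowly enough to have $\Gamma(T-\tau_k)\le e^{k-1}$ for all large $k$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{inner}}\label{apA}
For $j\ge0$, let $P_j=(\partial_\xi+2j)^2+2\gamma(\partial_\xi+2j)+\gamma^2+\omega^2$. Its characteristic roots are $-\gamma-2j\pm i\omega$. Variation of constants gives the following fact.

\smallskip\noindent$(*)$ \emph{If $P_jX$ is an exponential polynomial up to $O(e^{-K\xi})$ as $\xi\to+\infty$, then so are $X$ and $X'$, up to $O(e^{-K'\xi})$ for every $K'<K$.}

\smallskip
$i)$ We have $P_0(W-L)=-G(W-L)$ and $W-L=O(e^{-\gamma\xi})$. Suppose that $W-L$ is an exponential polynomial up to $O(e^{-K\xi})$, with $K\ge\gamma/2$. Since $G$ is quadratic at $0$, the same holds for $G(W-L)$, up to $O(e^{-(K+\gamma/2)\xi})$. By $(*)$ and induction, $W-L$ and $W'$ have expansions. The equation then gives expansions for the higher derivatives.

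Near $-\infty$, $W=e^{m\xi}Q(e^\xi)$, with $Q$ smooth and $Q(0)=1$. So $W'\in\mE$, and all the derivatives of $W^{p-l}\phi_1\cdots\phi_l$ are $O(e^{pm\xi})$ there. At $+\infty$, this product and its derivatives have expansions, by Taylor's formula for $W^{p-l}$.

$ii)$ The function $Y=e^{2j\xi}X$ must solve $Y''+2\gamma Y'+g'(W)Y=e^{2j\xi}\phi$. As $\xi\to-\infty$, we have $g'(W)=-L^{p-1}+O(e^{2\xi})$, and the limiting characteristic roots are $m$ and $m+2-n$. So the propagator from $\xi'$ to $\xi$ is $O(e^{m(\xi-\xi')})$ for $\xi'\le\xi\le0$.

Since $j\ge1$, Duhamel's integral from $-\infty$ converges and gives $|Y|+|Y'|=O(e^{(m+2j)\xi})$. Thus $X$ and $X'$ are $O(e^{m\xi})$ at $-\infty$, and so are the higher derivatives, by the equation.

At $+\infty$, we write $P_jX=\phi-(g'(W)-g'(L))X$. Gronwall's lemma gives $X=O(e^{-\gamma\xi/2})$. The coefficient $g'(W)-g'(L)$ has an expansion and is $O(e^{-\gamma\xi})$. The induction of part $i)$ then shows that $X$ and all its derivatives have expansions. \qed

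\section{Proof of Lemma \ref{outer}}\label{apB}
For $-\beta<\re\sigma<0$, let $\hat F(y,\sigma)=\int_\R e^{-\sigma s}F(y,s)\,ds$. Write $a=-\re\sigma$ and $\Lambda=1+|\sigma|$. We shift the line of integration vertically and use the definition of $\mO(\beta,\nu)$ with one exponent on each side of $a$. This gives, for every $b>0$,
\begin{equation}\label{Fhat}
|\hat F(y,\sigma)|\le\epsilon\,y_*^\nu(1+y^2)^{-a},\qquad\text{where }\epsilon=C_be^{-b|\im\sigma|}.
\end{equation}
All constants in this proof are locally uniform in $a\in(0,\beta)$. We have to solve
\begin{equation}\label{odeB}
D^2\phi+\Big(2\gamma+\frac{y^2}2\Big)D\phi+\left(\gamma^2+\omega^2-\sigma y^2\right)\phi=\hat F .
\end{equation}
We claim that the solution obtained by integrating from $y=0$ satisfies
\begin{equation}\label{claimB}
|\phi(y,\sigma)|\le e^{C\Lambda}\epsilon\,y_*^\nu(1+y^2)^{-a},
\end{equation}
with $C$ independent of $b$.

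\emph{The region $y\le1$.} In the variable $\log y$, \eqref{odeB} is a stable equation with constant coefficients, perturbed by coefficients of size $O(\Lambda y^2)$. Since $\nu>0$, the Volterra iteration from $y=0$ converges. It defines a solution which is holomorphic in $\sigma$, with $|\phi|+|D\phi|\le e^{C\Lambda}\epsilon y^\nu$.

\emph{The region $1\le y\le Y$, where $Y=(1+4\sqrt\beta)\sqrt\Lambda$.} In the variable $y$, the vector $(\phi,\Lambda^{-1/2}\partial_y\phi)$ solves a first order system with coefficients $O(\sqrt\Lambda)$. The interval has length $O(\sqrt\Lambda)$. Hence $|\phi|+|D\phi|\le e^{C\Lambda}\epsilon$. Powers of $Y$ can be absorbed in $e^{C\Lambda}$, so \eqref{claimB} holds here too.

\emph{The region $y\ge Y$.} The function $\tilde\phi=y^{-2\sigma}\phi$ satisfies
$$D^2\tilde\phi+\Big(\frac{y^2}2+2\gamma+4\sigma\Big)D\tilde\phi+\left((2\sigma+\gamma)^2+\omega^2\right)\tilde\phi=y^{-2\sigma}\hat F .$$
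The right-hand side is at most $\epsilon$ in modulus, and the coefficient of $D\tilde\phi$ has real part at least $y^2/4$. So $\mathcal M=|\tilde\phi|+4y^{-2}|D\tilde\phi|$ satisfies, almost everywhere,
$$D\mathcal M\le C\Lambda^2y^{-2}\mathcal M+4\epsilon y^{-2}.$$
Since $\int_Y^\infty\Lambda^2y^{-3}dy\le\Lambda$, we obtain $\mathcal M\le e^{C\Lambda}\epsilon$. This proves \eqref{claimB}.

As $b$ is arbitrary in \eqref{Fhat}, $\phi$ decays faster than any exponential of $|\im\sigma|$. Locally in $y$, so does $D\phi$. Therefore
$$\psi(y,s)=\frac1{2\pi i}\int_{\re\sigma=-a}e^{\sigma s}\phi(y,\sigma)\,d\sigma$$
is entire in $s$, does not depend on $a\in(0,\beta)$, and solves $\mL\psi=F$. It is real for real $s$, because $\phi(y,\bar\sigma)=\overline{\phi(y,\sigma)}$. Finally, \eqref{claimB} shows that $\psi\in\mO(\beta,\nu)$. \qed

\end{document}
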